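\documentclass[11pt,twoside,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ass}{Assumption}
\newcommand{\rt}{\mathbb{R}^2}
\newcommand{\br}{\bm{\rho}}
\newcommand{\bs}{\bm{\sigma}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\bQ}{\bm{Q}}
\newcommand{\bU}{\bm{U}}
\newcommand{\bM}{\bm{M}}
\newcommand{\bff}{\bm{f}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1:} #2\par\smallskip}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Patlak-Keller-Segel system]{On the supercritical mass Patlak-Keller-Segel system for multi-species populations: blow-up profile and power-law collapse}
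\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe finite time singularities of the parabolic-elliptic Patlak-Keller-Segel system for several populations in $\rt$, without any symmetry assumption. At a blow-up point whose collapsing mass vector is critical, the solution is asymptotic to one solution of the Liouville system, shrinking at the exact rate $[b(T-t)]^{1/(m-2)}$. Here $m$ is the slowest decay exponent of that profile, and only the endpoint $m=4$ is excluded. For open sets of masses, this determines the behaviour of \emph{every} solution with finite second moment. For the classical two-species model with different sensitivities, it covers all supercritical masses for which each species alone is sub-critical. Unlike the law for one population, the rate has no logarithmic correction and no universal exponent: for one fixed system, the exponents that occur are dense in $(\frac12,\infty)$.
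\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This article concerns the singularities formed in finite time by the Patlak-Keller-Segel system (PKS-system) for $n$ populations,
\begin{equation}\label{kss}
\partial_t\rho_i=\Delta\rho_i-\nabla\cdot(\rho_i\nabla v_i),\qquad v_i=\sum_{j=1}^n a_{ij}K*\rho_j,\qquad i\in I=\{1,\dots,n\},
\end{equation}
in $\rt$, where $K(x)=-\frac1{2\pi}\ln|x|$. The population with density $\rho_j$ emits a chemical with concentration $K*\rho_j$, and $a_{ij}$ is the strength with which this chemical attracts population $i$.

The model is due to Wolansky \cite{W}. Sub-critical masses give global solutions \cite{EVC,KW19,HT}. Karmakar and Wolansky \cite{KW22} proved that critical masses do too, and that all the populations then gather at one point as $t\to\infty$. Above the critical mass the second moment identity forces blow-up, but it says nothing about the singularity. The next questions are which masses collapse, with what profile, and how fast.

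For one population, solutions which concentrate a steady state at the scale
\begin{equation}\label{scalar}
\lambda(t)\sim C\sqrt{T-t}\;e^{-\sqrt{|\ln(T-t)|/2}}
\end{equation}
are constructed in \cite{HV,RS,CGMN1,BDPM}. Mizoguchi \cite{Miz} showed by comparison arguments that every radial blow-up obeys this law. Without symmetry, steady states may also collide \cite{CGMN2}. Buseghin and Collot \cite{BC1} recently found the behaviour of all solutions with critical mass and finite second moment. The classification of finite time blow-up in their survey \cite{BC2} is confined to radial solutions.

For two populations, Espejo, Stevens and Vel\'azquez \cite{ESV} proved that radial blow-up is simultaneous, and examined its asymptotics formally. Espejo, Stevens and Suzuki \cite{ESS} studied the formation of Dirac masses and the quantization of their total mass. Numerical experiments are reported in \cite{KL}. To our knowledge no blow-up rate has been proved, even for one radial solution, unless the system reduces to a scalar equation. We determine the rate and the profile for general data, and the answer differs from \eqref{scalar}.

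\subsection{Mathematical analysis of the PKS-system}

\begin{Ass}
The matrix $A=(a_{ij})$ is symmetric, with $a_{ij}\ge0$ and $a_{ii}>0$. The initial data are non-negative, belong to $L^1\cap L^\infty(\rt)$, and have masses $\beta_i>0$.
\end{Ass}

The usual Duhamel iteration gives a unique maximal solution $\br=(\rho_1,\dots,\rho_n)$ on an interval $[0,T)$. It is smooth and positive for $t>0$, conserves $\bb$, and is unbounded if $T<\infty$. Put
\[
\Lambda_J(\bs)=\sum_{i\in J}\sigma_i\Big(8\pi-\sum_{j\in J}a_{ij}\sigma_j\Big),\qquad \Lambda=\Lambda_I .
\]
If the total second moment is finite, its time derivative is $\Lambda(\bb)/2\pi$. In that case $\Lambda(\bb)<0$ implies $T<\infty$. The free energy, its dissipation and the Fisher information are
\[
\F(\br)=\sum_i\int\rho_i\Big(\ln\rho_i-\frac{v_i}2\Big),\quad
\D(\br)=\sum_i\int\big|2\nabla\sqrt{\rho_i}-\sqrt{\rho_i}\,\nabla v_i\big|^2,\quad
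\I(\br)=4\sum_i\int|\nabla\sqrt{\rho_i}|^2 .
\]

\begin{Def}
A vector $\bs\in(0,\infty)^n$ is \emph{critical} if $\Lambda(\bs)=0$ and $\Lambda_J(\bs)>0$ for all $\emptyset\ne J\subsetneq I$. Its \emph{decay exponents} are
\[
m_i=\frac1{2\pi}\sum_ja_{ij}\sigma_j,\qquad m=\min_i m_i .
\]
\end{Def}

For critical $\bs$ there is a unique radial solution $\bQ$ of the Liouville system
\begin{equation}\label{liouville}
-\Delta\ln Q_i=\sum_ja_{ij}Q_j,\qquad \int Q_i=\sigma_i,
\end{equation}
normalized by $\sum_iQ_i(0)=1$. It satisfies $Q_i(y)\sim c_i|y|^{-m_i}$ at infinity, with $c_i>0$ and $m_i>2$ (see Section \ref{sec:liou}). Since $\Lambda(\bs)=2\pi\sum_i\sigma_i(4-m_i)=0$, we have
\[
2<m<4\quad\text{unless}\quad m_1=\dots=m_n=4 .
\]
For invertible $A$, at most one critical vector is exceptional in this sense.

\subsection{Our approach and major difficulties}
A formal computation suggests the rate. Outside a core of mass $\bs$, a population with $m_i=m$ should solve $\partial_t\rho=\Delta\rho+m\nabla\cdot(\rho x/|x|^2)$. This equation has the positive solution
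\[
|x|^{-m}\Big(T-t+\frac{|x|^2}{2(m-2)}\Big).
\]
Matching it with the tail $\lambda^{m-2}|x|^{-m}$ of a rescaled $\bQ$ gives $\lambda^{m-2}\approx T-t$.

There are three obstacles to a proof for general data. No comparison principle is available. The free energy is unbounded below at supercritical mass. Finally, nothing is known a priori about the scale of the core, which could oscillate or shrink arbitrarily fast.

We measure all errors by a number $\ep(R)$, which is essentially the diffuse mass left in a disc of radius $R$ \emph{at the blow-up time}. A two-sided inequality of {\L}ojasiewicz type controls the localized free energy by its dissipation. If this energy were too negative, it would reach $-\infty$ before time $T$. This bounds the dissipation by $\ep^{1-\kappa}$ for every $\kappa>0$.

We then test the equation with explicit Gaussian-type weights, one for each population, in the spirit of Huisken's monotonicity formula \cite{Hui}. The resulting quantity is conserved up to an error $\ep^{1+c}$. If the pole of the weights is placed before time $T$, this quantity is a negative multiple of $\lambda^{m-2}$. If the pole is placed after $T$, it is a Gaussian average of the final density, and hence positive. So it vanishes at $T$, and the positivity of the final density shows that the zero is simple. This gives the rate.

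\subsection{Main results}
The first result holds for all masses. We write $|\bs|=\sum_i|\sigma_i|$.

\begin{Th}\label{th1}
Assume $T<\infty$. The set $S$ of blow-up points is finite and non-empty, and
\[
\br(t)\rightharpoonup\br^*+\sum_{x\in S}\bs(x)\delta_x\qquad\text{as }t\to T,
\]
with $\br^*$ integrable. Each $\bs(x)$ is a finite non-empty sum of non-zero vectors $\bs^l\ge0$ with $\Lambda(\bs^l)=0$. Moreover, $(T-t)\|\br(t)\|_{L^\infty(B_r(x))}\to\infty$ for all $x\in S$ and $r>0$.
\end{Th}

The next theorem is the main result of the article.

\begin{Th}\label{th2}
Let $x_0\in S$. Assume that $\bs=\bs(x_0)$ is critical and that $m<4$. Then there are $b>0$, $R_0>0$ and points $x(t)\to x_0$ such that, with
\[
\lambda(t)=\big[b\,(T-t)\big]^{\frac1{m-2}},\qquad \bQ_t=\frac1{\lambda(t)^2}\,\bQ\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big),
\]
the following hold.
\begin{itemize}
\item[(a)] Profile and rate: as $t\to T$,
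\[
\|\br(t)-\br^*-\bQ_t\|_{L^1(B_{R_0}(x_0))}+\lambda(t)^2\|\br(t)-\bQ_t\|_{L^\infty(B_{R_0}(x_0))}\to0 .
\]
\item[(b)] Final density: as $r\to0$, with $c_*=\sum_{i:\,m_i=m}c_i$,
\[
\int_{B_r(x_0)}|\br^*|\sim\frac{\pi\,b\,c_*}{(m-2)(4-m)}\,r^{4-m}.
\]
The populations with $m_i>m$ contribute $o(r^{4-m})$.
\end{itemize}
\end{Th}

In particular, every $\|\rho_i(t)\|_{L^\infty(B_{R_0}(x_0))}$ is asymptotic to a positive multiple of $(T-t)^{-2/(m-2)}$. For open sets of masses, the hypothesis on $\bs(x_0)$ holds for all data.

\begin{Th}\label{th3}
Assume $\Lambda(\bb)<0<\Lambda_J(\bb)$ for all $\emptyset\ne J\subsetneq I$, and one of the following:
\begin{itemize}
\item[(a)] $\bb$ is sufficiently close to a critical vector $\bb^*$ whose decay exponents are not all equal to $4$;
\item[(b)] $n=2$, $a_{22}<a_{11}$ and $a_{22}\le a_{12}\le\frac12(a_{11}+a_{22})$.
\end{itemize}
Then every solution with mass $\bb$ and finite second moment blows up in finite time at exactly one point, and Theorem \ref{th2} applies there. In case (a), the required closeness depends only on $A$ and $\bb^*$, and $\bs\to\bb^*$ as $\bb\to\bb^*$, uniformly in the data.
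\end{Th}

\begin{Rem}
The model of two species with one chemical and sensitivities $\chi_1>\chi_2$ corresponds to $a_{ij}=\chi_i\chi_j$; see \cite{KW22}. It falls under (b). With $k=\chi_2/\chi_1$, its critical vectors are
\[
(\chi_1\sigma_1,\chi_2\sigma_2)=\frac{8\pi s}{\chi_2(1-k)}\,(1-s,\;s-k),\qquad \max\{k,1-k\}<s<1,
\]
and $m=4s$. If $\chi_1=2\chi_2$, then $m$ takes every value in $(2,4)$. By (a), the exponents $1/(m-2)$ realized by solutions of this one system are dense in $(\frac12,\infty)$.
\end{Rem}

\begin{Rem}
The constant $b$ depends on the solution, as scaling shows. We do not obtain a rate when $m=4$, a case which includes $n=1$. Nor do we obtain one when $\bs(x_0)$ is not critical, for instance when several cores collide or some population carries no Dirac mass.
\end{Rem}

Section \ref{sec:prel} fixes the notation, and Section \ref{sec:coll} proves Theorems \ref{th1} and \ref{th3}. Section \ref{sec:liou} shows that the dissipation controls the distance to the steady states. The a priori estimates are in Section \ref{sec:apriori}, and the almost conserved quantity is in Section \ref{sec:cons}. Theorem \ref{th2} is proved in Section \ref{sec:rate}. Two auxiliary lemmas are proved in the appendix.

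\section{Notations and Preliminaries}\label{sec:prel}

Bold letters denote $n$-vectors, and inequalities between them are componentwise. We write $v_i[\bff]=\sum_ja_{ij}K*f_j$; if the logarithmic moment is infinite, only its gradient is used. We put $\langle y\rangle=(1+|y|^2)^{1/2}$. The letters $C,c$ denote positive constants which may change from line to line.

We fix a radial cut-off $0\le\psi\le1$ which equals $1$ on $B_1$, is supported in $B_2$, and is the square of a smooth function. Then $|\nabla\psi|\,|\ln\psi|$ is bounded. We set $\psi_r(x)=\psi(x/r)$.

Splitting the kernel at a suitable radius gives, for $1\le p<2$,
\begin{equation}\label{field}
\|\nabla K*f\|_\infty\le C\min\big\{\|f\|_1^{1/4}\|f\|_3^{3/4},\ \|f\|_1^{1/2}\|f\|_\infty^{1/2},\ \|f\|_p+\|f\|_3\big\}.
\end{equation}
For $\phi\in C^2_c$, a solution satisfies
\begin{equation}\label{weak}
\frac d{dt}\int\phi\rho_i=\int(\Delta\phi+\nabla\phi\cdot\nabla v_i)\rho_i .
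\end{equation}
Summing over $i$ and symmetrizing the double integral, we get
\begin{equation}\label{lip}
\Big|\frac d{dt}\int\phi\,|\br|\Big|\le C\|D^2\phi\|_\infty,\qquad C=C(A,|\bb|).
\end{equation}
Thus if $T<\infty$, the total density has a limit measure $|\br(T)|$. The same symmetrization shows that a compactly supported $\bff$ with masses $\bM$ satisfies, for every $\xi\in\rt$,
\begin{equation}\label{virial}
\sum_i\int f_i\nabla v_i[\bff]=0,\qquad 2\sum_i\int(x-\xi)\cdot\nabla v_i[\bff]\,f_i=-\frac{A\bM\cdot\bM}{2\pi}.
\end{equation}

\begin{Lem}\label{box}
Assume $\Lambda_J(\bb)>0$ for all $\emptyset\ne J\subsetneq I$. Then every $\bs\neq0$ with $0\le\bs\le\bb$ and $\Lambda(\bs)=0$ is critical. If $\bb$ is itself critical, then $\bs=\bb$.
\end{Lem}

\begin{proof}
The function $\Lambda$ is strictly concave in each variable, and its values at the vertices of the box $[0,\bb]$ are the $\Lambda_J(\bb)$. So $\Lambda>0$ on each face $\{\sigma_j=0\}$, except at $0$. If $\Lambda(\bb)=0$, then $\Lambda>0$ on the whole box, except at $0$ and $\bb$.
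\end{proof}

The following $\varepsilon$-regularity lemma is well known for one population \cite{SS,Suz,BC1}. It is proved in the appendix.

\begin{Lem}\label{epsreg}
There are $\varepsilon_0,\tau_0\in(0,\frac14)$ and $C$, depending only on $A$ and $|\bb|$, with the following property. If $r^2\le t_0\le T$ and $|\br(t_0)|(B_r(x_0))\le\varepsilon_0$, then
\[
|\br|\le Cr^{-2},\qquad|\nabla v_i|\le Cr^{-1}\qquad\text{on }B_{r/4}(x_0),\quad\text{for } |t-t_0|\le\tau_0r^2,\ t<T.
\]
\end{Lem}

In smaller cylinders, interior parabolic estimates then bound $\partial_t\br$ and all space derivatives.

\section{The collapsing masses}\label{sec:coll}

The rescaling below follows the method of Senba and Suzuki \cite{SS,Suz}, which was applied to two species in \cite{ESS}.

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{epsreg}, $S$ is the set of atoms of $|\br(T)|$, and each atom has mass at least $\varepsilon_0$. The solution is bounded outside every neighbourhood of $S$, including near infinity. So $S$ is finite and non-empty, and $\br(t)$ converges locally uniformly outside $S$. Formula \eqref{weak}, with a cut-off around a point of $S$, shows that the mass of each population near that point converges. This defines $\br^*$ and $\bs(x)$.

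\step{1}{Parabolic limits are purely atomic.}
Let $0\in S$, $\bs=\bs(0)$ and $R_k\to0$. Put $\br^k(x,t)=R_k^2\br(R_kx,T+R_k^2t)$. By \eqref{lip}, along a subsequence $|\br^k(t)|\rightharpoonup\nu_t$ for all $t\le0$. The measures $\nu_t$ are weakly continuous in $t$, and
\[
\nu_0=|\bs|\delta_0,\qquad \nu_t(\rt)=|\bs|,\qquad\nu_t(\rt\setminus B_L)\le C|t|/L^2 .
\]
Let $\Omega$ be the set of $(x,t)$ with $t\le0$ and $\nu_t(\{x\})<\varepsilon_0$. By Lemma \ref{epsreg}, $\Omega$ is relatively open, and a subsequence of $\rho_i^k$ converges locally uniformly in $\Omega$. The limit is a non-negative solution of a linear parabolic equation with locally bounded coefficients, and it vanishes at $t=0$.

Each time slice of $\Omega$ is the plane minus a finite set. Also, $\Omega$ contains $\{x\}\times[t,0]$ when $|x|$ is large. By the strong maximum principle, the limit vanishes in $\Omega$. Hence $\nu_t$ consists of at most $|\bs|/\varepsilon_0$ atoms. Since this holds at $t=-1$ for every sequence $R_k$, the last assertion of the theorem follows.

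\step{2}{The mass of an atom.}
Choose $t_1<0$ at which the number of atoms is largest. Let $x_l$ be these atoms, and take $r$ so that the discs $B_{5r}(x_l)$ are disjoint. For $t$ near $t_1$, continuity and maximality show that $\nu_t$ has exactly one atom in each $B_r(x_l)$, and no others.

Let $\bff^k=\psi_{2r}(\cdot-x_l)\br^k$. By \eqref{weak} and Step 1, its masses converge along a subsequence to a vector $\bs^l\ne0$ which does not depend on $t$. The second moment of $|\bff^k|$ about its centre of mass tends to $0$. The field generated by $\br^k-\bff^k$ is bounded on $B_{4r}(x_l)$. So by \eqref{weak} and \eqref{virial}, the time derivative of this second moment tends boundedly to $\Lambda(\bs^l)/2\pi$. Therefore $\Lambda(\bs^l)=0$.

Finally, \eqref{weak} on $[t_1,0]$, with a cut-off around a large disc, gives $\bs=\sum_l\bs^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We know that $T<\infty$. The vectors $\bs^l$ of Theorem \ref{th1}, taken over all points of $S$, have sum at most $\bb$. They are critical by Lemma \ref{box}. We must show that there is only one of them, and that it has $m<4$.

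(a) Critical vectors satisfy $|\bs|\ge8\pi/\max a_{ij}$. By Lemma \ref{box} and compactness, all critical $\bs\le\bb$ tend to $\bb^*$ as $\bb\to\bb^*$. Both claims follow.

(b) For critical $\bs$, put $s_i=a_{ii}\sigma_i/8\pi$. Then
\[
a_{22}s_1(1-s_1)+a_{11}s_2(1-s_2)=2a_{12}s_1s_2 .
\]
If $s_1+s_2<1$, the left side would exceed $(a_{11}+a_{22})s_1s_2$, which is impossible. So $s_1+s_2\ge1$. Since $a_{ii}\beta_i<8\pi$, two critical vectors cannot have sum at most $\bb$. Moreover
\[
2\pi(m_1-m_2)=(a_{11}-a_{12})\sigma_1+(a_{12}-a_{22})\sigma_2>0,
\]
so $m<4$.
\end{proof}

\section{The Liouville system and the dissipation of free energy}\label{sec:liou}

From now on $\bs$ is a fixed critical vector. Then $A$ is irreducible, since otherwise $\Lambda(\bs)=\Lambda_J(\bs)+\Lambda_{I\setminus J}(\bs)>0$ for some $J$.

\subsection{Steady states}
A \emph{steady state} is a vector $\bU\ge0$ with $\sqrt{U_i}\in H^1$ and $\D(\bU)=0$. Each component is either zero, or smooth and positive with $\nabla\ln U_i=\nabla v_i[\bU]$. Testing with $\nabla(|x|^2\psi_r)$, symmetrizing, and letting $r\to\infty$ shows that its masses satisfy $\Lambda=0$. In particular $\F(\bU)$ is invariant under dilations.

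We use the following theorem of Chipot, Shafrir and Wolansky \cite{CSW}; see also \cite[Section 2]{LZ2}. \emph{For critical $\bs$ there is a steady state of mass $\bs$, and the components of any such state are radially symmetric about a common point.}

Fix such a state $\bQ$, centred at $0$, with $|\bQ(0)|=1$. For $\alpha\in\mathbb R^n$, let $\bQ^\alpha$ be the radial solution of the equations in \eqref{liouville} with $\ln Q_i^\alpha(0)=\alpha_i$, the masses not being prescribed. Write $\bQ=\bQ^{\alpha^0}$. We have
\[
r(\ln Q_i^\alpha)'=-\mathfrak m_i(r),\qquad \mathfrak m_i(r)=\frac1{2\pi}\sum_ja_{ij}\int_{B_r}Q_j^\alpha .
\]
The integrability of $\bQ$ forces $\mathfrak m_i(r_1)>2$ for some $r_1$ and all $i$. This inequality persists for $\alpha$ in a small closed ball $\mathcal N$ centred at $\alpha^0$, and $\mathfrak m_i$ is increasing in $r$. Hence for $\alpha\in\mathcal N$, $\bQ^\alpha$ is a steady state with critical mass $\bs(\alpha)$, and uniformly in $\alpha$
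\begin{equation}\label{tail}
Q_i^\alpha(y)=c_i(\alpha)|y|^{-m_i(\alpha)}\big(1+O(|y|^{-c})\big)\ \text{ as }|y|\to\infty,\qquad|\nabla\ln Q_i^\alpha|\le C\langle y\rangle^{-1}.
\end{equation}
The functions $\bs(\alpha)$, $c_i(\alpha)>0$ and $m_i(\alpha)>2$ are continuous.

For invertible $A$, uniqueness and non-degeneracy are due to Lin and Zhang \cite{LZ1,LZ3}. We give proofs because the two-species model has rank one. The first proof uses McCann's displacement convexity \cite{Mc} in the variable $\ln r$.

\begin{Lem}\label{unique}
Every steady state of mass $\bs$ is a translated dilation of $\bQ$. Moreover,
\[
|\F(\bQ^\alpha)-\F(\bQ)|\le C|\bs(\alpha)-\bs|\qquad\text{for }\alpha\in\mathcal N.
\]
\end{Lem}

\begin{proof}
Let $\bU$ be a radial steady state with positive components. Let $\tilde\bU$ be a positive radial function with the same masses and with power tails as in \eqref{tail}. Put $p_i(s)=2\pi e^{2s}U_i(e^s)$, so that $p_i'=(2-\mathfrak m_i(e^s))p_i$, and define $\tilde p_i$ likewise. By Newton's theorem,
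\[
\F(\bU)=\sum_i\int p_i(\ln p_i-2s-\ln2\pi)+\frac1{4\pi}\sum_{i,j}a_{ij}\iint\max\{s,s'\}\,p_i(s)p_j(s').
\]
Let $s+\phi_i(s)$ be the increasing map that transports $p_i$ to $\tilde p_i$. Its derivative is bounded above and below, since both densities have exponential tails. Using $\ln(1+\phi')\le\phi'$ and the convexity of the maximum, we get
\[
\F(\tilde\bU)-\F(\bU)\ge\sum_i\int\big(-\phi_i'-2\phi_i+\mathfrak m_i(e^s)\phi_i\big)p_i\,ds=0 .
\]
Equality forces each $\phi_i$ to be constant, with $\phi_i=\phi_j$ whenever $a_{ij}>0$. If $\tilde\bU$ is also a steady state, we can exchange the roles, so equality holds. Irreducibility then gives the first claim.

Next, take $\bU=\bQ$ and $\tilde U_i=\sigma_iQ_i^\alpha/\sigma_i(\alpha)$. This gives $\F(\bQ)\le\F(\bQ^\alpha)+C|\bs(\alpha)-\bs|$. Exchanging the roles gives the opposite bound.
\end{proof}

\begin{Lem}\label{kernel}
Assume $Q_jZ_j\in L^p\cap L^3$ for some $p<2$ and all $j$, and
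\[
\nabla Z_i=\sum_ja_{ij}\nabla K*(Q_jZ_j).
\]
Then $\bm Z$ is a linear combination of $\partial_{\alpha_k}\ln\bQ^\alpha|_{\alpha^0}$, $k\in I$, and $\partial_{y_1}\ln\bQ$, $\partial_{y_2}\ln\bQ$.
\end{Lem}

The proof is in the appendix.

\subsection{Small dissipation implies closeness to a steady state}

\begin{Prop}\label{stab}
There are $\delta_0,C>0$ with the following property. Let $\bff\ge0$, with $\sqrt{f_i}\in H^1$ and
\[
\delta:=\Big|\int\bff-\bs\Big|+\frac{\D(\bff)}{\I(\bff)}\le\delta_0 .
\]
Then there is a steady state $\bU=\lambda^{-2}\bQ^\alpha((\cdot-\bar x)/\lambda)$, $\alpha\in\mathcal N$, such that
\begin{equation}\label{hardy}
\sum_i\int\frac{w_i^2}{s^2}+\|\bff-\bU\|_2^2\le C\D(\bff),\qquad w_i=\sqrt{f_i}-\sqrt{U_i},\quad s=\sqrt{\lambda^2+|x-\bar x|^2}.
\end{equation}
Moreover, $|\alpha-\alpha^0|+\|\bff-\bU\|_1\to0$ as $\delta\to0$.
\end{Prop}

\begin{proof}
All the statements are invariant under translations and dilations.

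\step{1}{Compactness.}
Take a sequence $\bff^k$ with $\delta\to0$, normalized by $\I(\bff^k)=1$. Then $\sum_i\int f_i^k|\nabla v_i[\bff^k]|^2\to1$, so $\|\bff^k\|_3\ge c$ by \eqref{field}. Covering the plane by unit discs gives
\[
\|g\|_6^6\le C\|g\|_{H^1}^2\sup_x\|g\|_{L^6(B_1(x))}^4 .
\]
Hence, after translations, a subsequence of $\sqrt{\bff^k}$ has a non-zero weak limit in $H^1$. The fields converge locally uniformly, because mass at distance $L$ contributes $O(1/L)$. The limit of $\bff^k$ is therefore a non-zero steady state of mass at most $\bs$.

By Lemma \ref{box} its mass is $\bs$, so the convergence holds in $L^1(\rt)$. By Lemma \ref{unique}, we may assume from now on that $\|\bff-\bQ\|_1$ is as small as we wish.

\step{2}{Choice of $\bU$.}
For $\pi=(\alpha,\bar x)$ in a small closed ball centred at $(\alpha^0,0)$, let $\bU^\pi=\bQ^\alpha(\cdot-\bar x)$. Let $\bU$ minimize $\sum_i\int_{B_1}(\sqrt{f_i}-\sqrt{U^\pi_i})^2$. The map $\pi\mapsto\bU^\pi|_{B_1}$ is continuous and injective, so the minimizer tends to $(\alpha^0,0)$ as $\bff\to\bQ$ in $L^1$. Writing $w_i=\sqrt{U_i}\,\zeta_i$, we obtain
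\begin{equation}\label{orth}
\sum_i\int_{B_1}U_i\zeta_i\,\partial_\pi\ln U_i^\pi=0 .
\end{equation}
Put
\[
N^2=\sum_i\Big(\int U_i|\nabla\zeta_i|^2+\int_{B_1}\zeta_i^2\Big).
\]
It is finite, since $\sqrt{U_i}\nabla\zeta_i=\nabla\sqrt{f_i}-\frac12\sqrt{f_i}\,\nabla\ln U_i$. Hardy's inequality along rays, with the weight $r^{-m_i(\alpha)}$, together with \eqref{tail} gives
\[
\|w_i/\langle x\rangle\|_2+\|\nabla w_i\|_2\le CN .
\]
Now $f_i-U_i=2\sqrt{U_i}w_i+w_i^2$, and $\langle x\rangle\sqrt{U_i}\le C\langle x\rangle^{-c}$. The Sobolev and Gagliardo-Nirenberg inequalities and \eqref{field} give, for some $p<2$,
\begin{equation}\label{nonlin}
\|\sqrt{U_i}w_i\|_{L^p\cap L^3}\le CN,\qquad\|w_i^2\|_2+\|\nabla K*w_i^2\|_\infty\le C\|w_i\|_2N .
\end{equation}
Also $\|w_i\|_2^2\le\|f_i-U_i\|_1$. It thus suffices to prove $N^2\le C\D(\bff)$.

\step{3}{Coercivity.}
If this fails, there is a sequence $\bff\to\bQ$ in $L^1$ with $\D(\bff)/N^2\to0$. Along a subsequence, $\zeta_i/N\rightharpoonup Z_i$ in $H^1_{loc}$. By Rellich's theorem and the decay of $\langle x\rangle\sqrt{U_i}$, we have $U_i\zeta_i/N\to Q_iZ_i$ in $L^p\cap L^3$, for $p<2$ close to $2$. Then \eqref{nonlin} shows that
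\[
N^{-1}\nabla v_i[\bff-\bU]\to2\sum_ja_{ij}\nabla K*(Q_jZ_j)\qquad\text{uniformly}.
\]
We also have the identity
\[
2\nabla\sqrt{f_i}-\sqrt{f_i}\,\nabla v_i[\bff]=2\sqrt{U_i}\,\nabla\zeta_i-\sqrt{f_i}\,\nabla v_i[\bff-\bU].
\]
It follows that $\sqrt{U_i}\nabla\zeta_i/N$ converges strongly in $L^2$. So $\bm Z\neq0$, and $\bm Z$ satisfies the hypothesis of Lemma \ref{kernel}. The $n+2$ functions in that lemma are linearly independent on $B_1$. Passing to the limit in \eqref{orth} gives $\bm Z=0$, a contradiction.
\end{proof}

\section{A priori Estimates}\label{sec:apriori}

In Sections \ref{sec:apriori}--\ref{sec:rate} we assume the hypotheses of Theorem \ref{th2}, with $x_0=0$. We put $\gamma=4-m\in(0,2)$. We shrink $\mathcal N$ so that $m':=\min_im_i(\alpha)$ stays in an interval $[m_-,m_+]\subset(2,4)$. Define
\[
\mu(r)=|\br(T)|(B_r\setminus\{0\}),\qquad\ep(R)=\sup_{r\ge R}\frac{R^2}{r^2}\,\mu(r).
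\]
The function $\ep$ is non-decreasing and tends to $0$ as $R\to0$, while $\ep(R)/R^2$ is non-increasing. Fix $R_0$ with $\mu(8R_0)\le\varepsilon_0/2$ and $64R_0^2\le T$.

By the strong maximum principle, each $\rho_i$ is bounded below on $\partial B_{R_0}\times[T/2,T)$. Since $-\Delta v_i\ge0$, we have $\partial_t\rho_i\ge\Delta\rho_i-\nabla v_i\cdot\nabla\rho_i$. The minimum principle gives $\rho_i\ge c$ on $B_{R_0}\times[T/2,T)$. Hence
\begin{equation}\label{lower}
\ep(r)\ge\mu(r)\ge cr^2\qquad\text{for }r\le R_0 .
\end{equation}

Let $R$ be small and $\ep=\ep(R)$. Unless stated otherwise, $\br$ now denotes the rescaled solution
\[
R^2\br(Rx,T+R^2t),\qquad -4\le t<0,
\]
and $\br(0)$ is its final measure. Constants do not depend on $R$. With $L=16/\sqrt{\tau_0}$, we set
\[
\bff=\psi_L^2\br,\qquad\bM=\int\bff,\qquad\xi=\frac1{|\bM|}\int x|\bff|,\qquad e_i=\nabla v_i[\br-\bff],\qquad D=\D(\bff).
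\]

\subsection{Bounds by the final density}

\begin{Lem}\label{outer}
For $-4\le t<0$ the following hold.
\begin{itemize}
\item[(a)] $|\br|+|\nabla v_i|\le C$ for $L/4\le|x|\le R_0/R$, and $\int_{B_r\setminus B_{L/4}}|\br|\le Cr^2\ep$ for all $r\ge1$.
\item[(b)] $|e_i(x)|\le C\langle x\rangle\sqrt\ep$ for $|x|\le\ep^{-1/4}$.
\item[(c)] $|\bM-\bs|+\int|x|^2|\bff|\le C\ep$, and $|\xi|+|\xi'|\le C\sqrt\ep$. Moreover $|\xi(0)|\le C\ep$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) Let $L/4\le|x|\le R_0/R$ and $d=|x|/8$. Apply Lemma \ref{epsreg} to $B_{4d}(x)$ at the final time. It gives $|\br|\le Cd^{-2}$ and $|\nabla v_i|\le Cd^{-1}$ on $B_d(x)$.

The function $\omega(y)=(1-|y-x|^2/d^2)_+^3$ then satisfies $\Delta\omega+\nabla v_i\cdot\nabla\omega\ge-Cd^{-2}\omega$. By \eqref{weak} and Gronwall's lemma,
\[
\int\omega\rho_i(t)\le C\int\omega\,d\rho_i(0)\le C|x|^2\ep .
\]
Summing over dyadic annuli proves the mass bound for $r\le R_0/R$. For larger $r$ it follows from \eqref{lower}.

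(b) Let $r=4(|x|+L)$, which is at most $R_0/R$ by \eqref{lower}. By (a) and \eqref{field}, the part of $\br-\bff$ in $B_r$ contributes at most $Cr\sqrt\ep$. The rest contributes at most $C\sum_{k\ge0}2^{-k}\min\{1,4^k\ep\}\le C\sqrt\ep$.

(c) By (a), the terms of \eqref{weak} which contain derivatives of $\psi_L$ are $O(\ep)$. So $|\bM'|\le C\ep$, and $\bM(0)=\bs+O(\ep)$. For $W=\int|x|^2|\bff|$, formula \eqref{virial} and (b) give
\[
W'=\frac{\Lambda(\bM)}{2\pi}+O(\ep+\sqrt{\ep W})=O(\ep+W).
\]
Since $W(0)\le C\ep$, we get $W\le C\ep$, and hence $|\xi|\le C\sqrt\ep$. The bound on $\xi'$ follows from the first identity in \eqref{virial} and (b). The bound on $\xi(0)$ holds because the atom is at the origin.
\end{proof}

\subsection{Comparison with a steady state}
We call $t$ a \emph{bubble time} if Proposition \ref{stab} applies to $\bff(t)$. We then use the notation $\bU,\alpha,\lambda,\bar x,w_i,s$ of that proposition. The uncertainty principle and Lemma \ref{outer}(c) give $\I(\bff)\ge c/\ep$. So every time with $D\le1$ is a bubble time.

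\begin{Lem}\label{bubble}
At a bubble time,
\begin{equation}\label{b1}
\lambda+|\bar x|\le C\sqrt\ep,\qquad\lambda^{m'-2}\le CD,\qquad\|\bff-\bU\|_1\le C\sqrt{\ep D}.
\end{equation}
There is $c_0\in(0,\frac14]$ such that, if $D\le\sqrt\ep$, then
\begin{equation}\label{b2}
|\xi-\bar x|+\int s|\bff|\le CD^{\frac12+c_0}.
\end{equation}
At every time, and for $\ep^{c_0/2}\le\ell\le1$,
\begin{equation}\label{b3}
P:=\int|x-\xi||\bff|\le C\ep^{c_0/2}\sqrt D,\qquad W_\ell:=\int_{B_{2\ell}(\xi)}|x-\xi|^2|\bff|\le C\ell^{4-m}D .
\end{equation}
\end{Lem}

\begin{proof}
We may take $\delta_0$ so small that $\bff$, like $\bU$, has a fixed amount of mass in $\{|x|\ge c(\lambda+|\bar x|)\}$. This gives the first bound in \eqref{b1}, and then $\int s^2|\bff|\le C\ep$.

For $r\ge\lambda$ put $\eta(r)=(\lambda/r)^{m'-2}$. By \eqref{tail} and $m'\le m_+<4$,
\begin{equation}\label{eta}
\int_{s>r}|\bU|+r^{-2}\int_{s<r}s^2|\bU|\le C\eta(r),\qquad\eta(r)\le C\int_{r<s<2r}|\bU| .
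\end{equation}
On $\{4L<s<8L\}$ we have $\bff=0$, so \eqref{hardy} gives $\lambda^{m'-2}\le CD$.

Now let $r=(\ep/D)^{1/4}$. If $r<\lambda$, then $\ep D\ge c$, and the last bound in \eqref{b1} is trivial. Otherwise $U_i\le2f_i+2w_i^2$ gives
\[
\eta(r)\le C(\ep r^{-2}+r^2D)\le C\sqrt{\ep D}.
\]
Hence $\int_{s>r}(|\bff|+|\bU|)\le C\sqrt{\ep D}$. By Cauchy-Schwarz, \eqref{hardy} and \eqref{eta},
\[
\int_{s<r}|\bff-\bU|\le C\sqrt D\,\Big(\int_{s<r}s^2(|\bff|+|\bU|)\Big)^{1/2}\le C\sqrt{\ep D}.
\]
This proves \eqref{b1}.

Choose $c_0\in(0,\frac14]$ with $(\frac12+c_0)(m_+-2)\le1$, and put $\vartheta=(\frac12+c_0)(m'-2)$. On the support of $\bff$ we have $s\le Cs^\vartheta$ and $f_i\le2U_i+2w_i^2$. So
\[
\int s|\bff|\le C\lambda^\vartheta+CD,
\]
which gives \eqref{b2}.

If $D>\sqrt\ep$, then \eqref{b3} follows from $P\le C\sqrt\ep$ and $W_\ell\le C\ep$. If $D\le\sqrt\ep$, the bound on $P$ follows from \eqref{b2}. In this case \eqref{b1} gives
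\begin{equation}\label{b4}
|\bs(\alpha)-\bs|\le C\ep^{3/4},
\end{equation}
so $\ell^{4-m'}\le C\ell^{4-m}$. By \eqref{eta} and \eqref{hardy},
\[
W_\ell\le C|\xi-\bar x|^2+C\int_{s<3\ell}s^2\Big(|\bU|+\sum_iw_i^2\Big)\le C\big(D^{2c_0}+\ell^{4-m'}+\ell^4\big)D\le C\ell^{4-m}D.\qedhere
\]
\end{proof}

\subsection{Bound on the dissipation}

\begin{Lem}\label{loj}
For $0<\kappa<\frac12$ and $-4\le t<0$,
\[
|\F(\bff)-\F(\bQ)|\le C_\kappa\,\ep^{1-\kappa}(1+D/\ep)^{3/4}.
\]
\end{Lem}

\begin{proof}
If $t$ is not a bubble time, then $D\ge c\I(\bff)\ge c/\ep$. Since $\bff$ is supported in $B_{2L}$,
\[
|\F(\bff)|+|\F(\bQ)|\le C(1+\|\bff\|_2)\le C\sqrt D\le C\ep(D/\ep)^{3/4}.
\]

At a bubble time, let $g_i=|f_i-U_i|$ and $d=\|\bff-\bU\|_1$. We have $\|g_i\|_2\le C\sqrt D$ and $\int\langle x\rangle^cg_i\le C$. By \eqref{tail} and scaling,
\[
U_i\le C|x-\bar x|^{-2},\qquad|v_i[\bU]|\le C\big(1+\big|\ln|x-\bar x|\big|\big),
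\]
with constants independent of $\lambda$. We use the inequality $|a\ln a-b\ln b|\le|a-b|(1+|\ln\max\{a,b\}|)$, and note that $g_i\le\max\{f_i,U_i\}\le g_i+U_i$. This gives
\[
|\F(\bff)-\F(\bU)|\le C\sum_i\int g_i\big(1+|\ln g_i|+\big|\ln|x-\bar x|\big|\big)+C\sum_{i,j}\iint g_i(x)g_j(y)\big|\ln|x-y|\big| .
\]
If the logarithms are raised to the power $1/\kappa$, these integrals are at most $C_\kappa(1+D)$. This follows from the $L^2$ bound, the moment bound, and
\[
g|\ln g|^{1/\kappa}\le C_\kappa\big(g^2+\langle x\rangle^cg+\langle x\rangle^{-3}\big).
\]
H\"older's inequality now gives $|\F(\bff)-\F(\bU)|\le C_\kappa d^{1-\kappa}(1+D)^\kappa$. By Lemma \ref{unique}, $|\F(\bU)-\F(\bQ)|\le C(\ep+d)$. It remains to insert $d\le C\ep(D/\ep)^{1/2}$.
\end{proof}

\begin{Prop}\label{diss}
For every $\kappa>0$ and $0<h<1$,
\[
\int_{-2}^{-h}D\,dt\le C_\kappa\,\ep^{1-\kappa}h^{-3}.
\]
\end{Prop}

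\begin{proof}
Put $H_i=\ln f_i-v_i[\bff]$ and $X_i=2\nabla\ln\psi_L+e_i$. On $\{\psi_L>0\}$,
\begin{equation}\label{flux}
\nabla\rho_i-\rho_i\nabla v_i=\rho_i(\nabla H_i-X_i).
\end{equation}
Integrating by parts and using Young's inequality, we get
\begin{align*}
\frac d{dt}\F(\bff)&=-\sum_i\int f_i(\nabla H_i-X_i)\cdot\big(\nabla H_i+2(1+H_i)\nabla\ln\psi_L\big)\\
&\le-\frac D2+C\sum_i\int\Big(f_i|X_i|^2+\rho_i(1+H_i^2)|\nabla\psi_L|^2\Big).
\end{align*}
On the support of $\nabla\psi_L$, both $\rho_i$ and $v_i[\bff]$ are bounded. So there $\rho_i\ln^2\rho_i\le C\rho_i\ln^2\ep+C\ep$. Lemma \ref{outer} then gives
\begin{equation}\label{energy}
\frac d{dt}\F(\bff)\le-\frac D2+C\ep\ln^2\ep .
\end{equation}

Let $Y=\ep^{4\kappa-1}(\F(\bff)-\F(\bQ))$, with $\kappa$ small. Lemma \ref{loj} gives $|Y|^{4/3}\le C+C\ep^{4\kappa-1}D$. Therefore
\[
Y'\le-c|Y|^{4/3}+C\qquad\text{on }(-4,0).
\]
Comparison with the corresponding ODE gives $Y(-2)\le C$. It also gives $Y(-h)\ge-Ch^{-3}$, since otherwise $Y$ would reach $-\infty$ before $t=0$. Integrate \eqref{energy} over $[-2,-h]$ and rename $\kappa$.
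\end{proof}

We record one more consequence of \eqref{flux}. For $\omega\in C_c^1(B_L)$, Cauchy-Schwarz gives
\begin{equation}\label{move}
\Big|\frac d{dt}\|\omega\|_{L^2(\rho_i(t))}\Big|\le\|\nabla\omega\|_\infty\big(\sqrt D+C\sqrt\ep\big).
\end{equation}

\section{An almost conserved quantity}\label{sec:cons}

\subsection{The test functions}
Fix $q\in(m,4)$ smaller than every $m_i$ which exceeds $m$. Write $z=|x|^2/4\tau$. A family $\Phi_i(x,\tau)=\tau^\nu\varphi_i(z)$, $i\in I$, with $\varphi_i$ smooth on $(0,\infty)$, is \emph{admissible} if the following hold.
\begin{itemize}
\item For $x\ne0$ and $\tau>0$,
\[
\mathcal L_i\Phi_i:=-\partial_\tau\Phi_i+\Delta\Phi_i-m_i\frac x{|x|^2}\cdot\nabla\Phi_i=0 .
\]
\item The functions $\varphi_i,\varphi_i',\varphi_i''$ are $O(e^{-z/2})$ at infinity.
\item $\varphi_i''=O(z^{q/2-2})$ as $z\to0$, and $\varphi_i'(0)$ does not depend on $i$.
\end{itemize}
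For such a family we can write
\begin{equation}\label{expand}
\Phi_i=p_i(\tau)+p(\tau)|x|^2+\Psi_i,\qquad p_i'=2(2-m_i)p .
\end{equation}
For $|x|\le1$ and $\delta\le\tau\le2$, the remainder satisfies
\[
|D^k\Psi_i|\le C\delta^{-N}|x|^{q-k}\quad(k\le2),\qquad|\partial_\tau\Psi_i|\le C\delta^{-N}|x|^q .
\]
Here and below $N$ is a large constant, which may increase from line to line.

Our main example is $G_i=\tau^{m/2-1}g_i(z)$, where
\begin{equation}\label{G}
g_i(z)=\frac{2e^{-z}}{\Gamma(m_i/2-1)}\int_0^\infty e^{-s}s^{m/2-1}(s+z)^{(m_i-m)/2}\,ds>0 .
\end{equation}
To check the equation, call the integral $y(z)$ and put $d=(m_i-m)/2$. Then $\mathcal L_iG_i=0$ is equivalent to
\[
zy''+(1-m_i/2-z)y'+d\,y=0 .
\]
The left side equals $-d\int_0^\infty\partial_s\big[e^{-s}s^{m/2}(s+z)^{d-1}\big]ds=0$. Direct evaluation gives
\[
g_i(0)=m_i-2,\qquad g_i'(0)=2-m .
\]
If $m_i=m$, then $g_i=(m-2)e^{-z}$. If $m_i>m$, the bound on $g_i''$ follows by differentiating under the integral, since $m_i>q$. So $G$ is admissible.

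For each $j$ with $m_j>m$, there is a second admissible family $\Phi^j$. Its $j$-th component is $\tau^{-1}z^{m_j/2}e^{-z}$, and its other components are zero.

For admissible $\Phi$ we define
\[
\langle\Phi\rangle(t,\tau)=\sum_i\Big[\int\Phi_i(x-\xi(t),\tau)\,d\rho_i(t)-\sigma_i\Phi_i(0,\tau)\Big].
\]
For $\frac12\le\tau\le2$ and $k\le2$, we have $\partial_\tau^k[\Phi_i(x,\tau)-\Phi_i(0,\tau)]=O(|x|^2)$. So Lemma \ref{outer} gives
\begin{equation}\label{size}
|\partial_\tau^k\langle\Phi\rangle(-1,\tau)|\le C\ep .
\end{equation}

\subsection{Approximate conservation}

\begin{Prop}\label{cons}
Let $\Phi$ be admissible. There is $c>0$ such that, for $-1\le t_1\le0$ and $0<\delta\le1$,
\[
\big|\langle\Phi\rangle(t_1,\delta)-\langle\Phi\rangle(-1,1+t_1+\delta)\big|\le C\delta^{-N}\ep^{1+c}.
\]
\end{Prop}

\begin{proof}
For $t\in[-1,t_1]$ put $\tau=t_1+\delta-t\in[\delta,2]$.

\step{1}{Truncation.}
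Let $\ell=\ep^a$, with a fixed $a\in(0,c_0/4]$, and put
\[
\phi_i=\psi_{1/\ell}\,(\Phi_i-\psi_\ell\Psi_i).
\]
This function equals $p_i+p|x|^2$ on $B_\ell$. The errors caused by the outer cut-off are exponentially small in $1/\ell$. By Lemma \ref{outer}(c),
\begin{equation}\label{trunc}
|\langle\phi\rangle-\langle\Phi\rangle|\le C\delta^{-N}\ell^{q-2}\ep .
\end{equation}
Write $E_i=\nabla v_i+m_i(x-\xi)/|x-\xi|^2$. With all test functions evaluated at $(x-\xi,\tau)$, \eqref{weak} gives
\begin{equation}\label{deriv}
\frac d{dt}\langle\phi\rangle=\sum_i\int(\mathcal L_i\phi_i)\rho_i+\sum_i\int\nabla\phi_i\cdot(E_i-\xi')\rho_i+\sum_i\sigma_ip_i' .
\end{equation}
By \eqref{expand}, $|\mathcal L_i\phi_i(x)|\le C\delta^{-N}\ell^{q-4}|x|^2$ on $B_{2\ell}$. Outside $B_{2\ell}$ it is exponentially small. So the first sum in \eqref{deriv} is $O(\delta^{-N}(\ell^{q-4}W_\ell+\ep^2))$.

\step{2}{The interaction terms.}
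Decompose
\[
\nabla\phi_i=2p\,\psi_L^2(x)\,(x-\xi)+\omega_i .
\]
Then $|\omega_i|\le C\delta^{-N}$, and $\omega_i$ is supported in $\{\ell\le|x-\xi|\le2/\ell\}$. This region carries mass at most $C\ep\ell^{-2}$.

We claim that $|E_i|\le C\ell^{-2}\sqrt\ep$ in this region. The part $e_i$ is covered by Lemma \ref{outer}(b). Outside $B_{\ell/2}(\xi)$, $\bff$ has mass at most $C\ep\ell^{-2}$. By Lemma \ref{epsreg}, its density there is at most $C\ell^{-2}$. So by \eqref{field}, this part of $\bff$ generates a field $O(\ell^{-2}\sqrt\ep)$. The part inside $B_{\ell/2}(\xi)$ has mass $\bs+O(\ep\ell^{-2})$, and moving it to the point $\xi$ changes its field by at most $C\ell^{-2}P\le C\ell^{-2}\sqrt\ep$. This proves the claim. Hence the $\omega_i$ contribute $O(\delta^{-N}\ell^{-4}\ep^{3/2})$ to \eqref{deriv}.

For the other part of $\nabla\phi_i$, the term with $\xi'$ vanishes by the definition of $\xi$. By \eqref{virial},
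\[
2p\sum_i\int(x-\xi)\cdot(E_i-\xi')f_i=-\frac p{2\pi}A\bM\cdot\bM+\frac p\pi A\bs\cdot\bM+O(|p|\sqrt\ep\,P).
\]
Since $\Lambda(\bs)=0$, \eqref{expand} gives $\sum_i\sigma_ip_i'=-\frac p{2\pi}A\bs\cdot\bs$. The three quadratic terms add up to
\[
-\frac p{2\pi}A(\bM-\bs)\cdot(\bM-\bs)=O(|p|\ep^2).
\]
Altogether,
\begin{equation}\label{deriv2}
\Big|\frac d{dt}\langle\phi\rangle\Big|\le C\delta^{-N}\big(\ell^{q-4}W_\ell+\sqrt\ep\,P+\ell^{-4}\ep^{3/2}\big).
\end{equation}

\step{3}{Integration in time.}
Take $\ell=\ep^{c_0/4}$ and $h=\ell^{(q-m)/6}$. By \eqref{b3} and Proposition \ref{diss}, the integral of the bracket in \eqref{deriv2} over $[-1,-h]$ is at most
\[
C_\kappa\big(\ell^{q-m}\ep^{1-\kappa}h^{-3}+\ep^{1+(c_0-\kappa)/2}h^{-3/2}+\ep^{5/4}\big).
\]
This is $O(\ep^{1+c})$ if $\kappa$ is small.

On $[-h,0]$ we use instead the truncation with $\ell=\sqrt h$, together with the bounds $W_\ell\le C\ep$ and $P\le C\sqrt\ep$. The integral of the bracket is then at most $C(h^{q/2-1}\ep+\ep^{5/4})$. We conclude by applying \eqref{trunc} at the ends of the two time intervals.
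\end{proof}

In the original variables, define the Gaussian average of the final density
\[
\Theta(r)=r^{-\gamma}\sum_i\int_{x\neq0}g_i\Big(\frac{|x|^2}{4r^2}\Big)\,d\rho_i(T).
\]
The $g_i$ are positive and decay exponentially, so
\begin{equation}\label{comp}
c\,\mu(r)\le r^\gamma\Theta(r)\le C\ep(r).
\end{equation}

\begin{Lem}\label{linear}
For each small $R$ there is a number $B(R)$ such that, for $-\frac12\le t\le0$ and $0<\delta\le1$,
\begin{align}
|\langle G\rangle(t,\delta)-B(R)(t+\delta)|&\le C\ep\big((t+\delta)^2+\delta^{-N}\ep^c\big),\label{lin1}\\
|R^\gamma\Theta(\sqrt\delta R)-B(R)|&\le C\ep\big(\delta+\delta^{-N}\ep^c\big).\label{lin2}
\end{align}
\end{Lem}

\begin{proof}
Put $B_0=\langle G\rangle(-1,1)$ and $B(R)=\partial_\tau\langle G\rangle(-1,1)$. Proposition \ref{cons}, \eqref{size} and Taylor's formula give \eqref{lin1} with $B_0+B(R)(t+\delta)$ in place of $B(R)(t+\delta)$.

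At $t=0$ we may replace $\xi(0)$ by $0$, with an error $O(\delta^{-N}\ep^2)$. Indeed $|\xi(0)|\le C\ep$, and $\nabla G_i$ vanishes at the atom. Since $m/2-1+\gamma/2=1$, we obtain
\begin{equation}\label{final}
\langle G\rangle(0,\delta)=\delta R^\gamma\Theta(\sqrt\delta R)+O(\delta^{-N}\ep^2).
\end{equation}
By \eqref{comp}, the first term on the right is $O(\ep\,\delta^{m/2-1})$. Hence
\[
|B_0|\le C\ep\big(\delta^{m/2-1}+\delta+\delta^{-N}\ep^c\big).
\]
Choosing $\delta$ to be a small power of $\ep$ gives $|B_0|\le C\ep^{1+c}$, with a smaller $c$. This proves \eqref{lin1}. Then \eqref{lin2} follows from \eqref{final}.
\end{proof}

\section{The final density and the blow-up rate}\label{sec:rate}

\subsection{The final density}

\begin{Prop}\label{density}
The limit $\Theta_0=\lim_{r\to0}\Theta(r)$ exists, and $0<\Theta_0<\infty$. Moreover, as $R\to0$,
\[
cR^\gamma\le\ep(R)\le CR^\gamma,\qquad B(R)\sim\Theta_0R^\gamma .
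\]
\end{Prop}

\begin{proof}
Let $r$ be small and $r/2\le r'\le r$. Apply \eqref{lin2} twice with $R=r/\sqrt\delta$, and use $\ep(R)\le\ep(r)/\delta$. This gives
\[
|\Theta(r')-\Theta(r)|\le Cr^{-\gamma}\ep(r)\big(\delta^{\gamma/2}+\delta^{-N}\ep(r)^c\big).
\]
Take $\delta$ to be a small power of $\ep(r)$. Then $R$ is still small, by \eqref{lower}. We obtain, for a fixed $c_1>0$,
\begin{equation}\label{it1}
|\Theta(r')-\Theta(r)|\le Cr^{-\gamma}\ep(r)^{1+c_1}.
\end{equation}
On the other hand, the definition of $\ep$ and \eqref{comp} give
\begin{equation}\label{it2}
r^{-\gamma}\ep(r)\le C\sup_{s\ge r}\,(r/s)^{2-\gamma}\,\Theta(s).
\end{equation}

Put $\Theta^*(r)=\sup_{s\ge r}\Theta(s)$. By \eqref{it1} and \eqref{it2},
\[
\Theta^*(r/2)\le\big(1+C\ep(r)^{c_1}\big)\Theta^*(r).
\]
Since $\ep(r)\to0$, this first yields $\Theta^*(r)\le Cr^{-\gamma/2}$, and so $\ep(r)\le Cr^{\gamma/2}$. The product of the factors over dyadic $r$ therefore converges. Hence $\Theta^*$ is bounded and $\ep(r)\le Cr^\gamma$. By \eqref{it1}, $\Theta(r)$ has a finite limit $\Theta_0\ge0$.

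Suppose that $\Theta_0=0$. Assume $\ep(r)\le Cr^\nu$ for some $\nu\in[\gamma,2]$. Summing \eqref{it1} from $r$ down to $0$ gives
\[
\Theta(r)\le Cr^{\nu-\gamma+c_1\gamma}.
\]
Then \eqref{it2} gives $\ep(r)\le Cr^{\min\{\nu+c_1\gamma,\,2\}}$. After finitely many steps we reach $\nu=2$. One more summation and \eqref{comp} give $\mu(r)\le Cr^{2+c_1\gamma}$, which contradicts \eqref{lower}.

So $\Theta_0>0$, and $\ep(r)\ge cr^\gamma$ by \eqref{comp}. The statement on $B(R)$ follows from \eqref{lin2}, by letting $R\to0$ and then $\delta\to0$.
\end{proof}

We can now define the constant of Theorem \ref{th2}:
\begin{equation}\label{defb}
b=\frac{\Theta_0}{C_mc_*},\qquad C_m=(m-2)\int_{\rt}\frac{1-e^{-|y|^2/4}}{|y|^m}\,dy=2^{3-m}\pi\,\Gamma(\gamma/2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}(b)]
Let $m_j>m$. Apply Proposition \ref{cons} with $t_1=0$, and \eqref{size}, to the family $\Phi^j$. Remove $\xi(0)$ as in \eqref{final}. In the original variables, with $r=\sqrt\delta R$, we get
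\[
\int_{B_{2r}\setminus B_r}\rho_j^*\le C\delta R^\gamma\big(1+\delta^{-N}R^{c}\big)=Cr^\gamma\delta^{1-\gamma/2}\big(1+\delta^{-N}R^{c}\big).
\]
Take $\delta$ to be a small power of $r$ and sum over dyadic annuli. This gives $\int_{B_r}\rho_j^*=O(r^{\gamma+c})$. So these populations do not contribute to $\Theta_0$, and
\[
(m-2)\int e^{-|x|^2/4r^2}|\br^*|\,dx\sim\Theta_0r^\gamma\qquad\text{as }r\to0.
\]
Karamata's Tauberian theorem \cite[XIII.5]{Fel} states that, for a positive measure $V$ on $[0,\infty)$, the relation $\int e^{-pu}dV(u)\sim Cp^{-\nu}$ as $p\to\infty$ implies $V([0,u])\sim Cu^\nu/\Gamma(1+\nu)$ as $u\to0$. With $u=|x|^2$ it gives
\[
\mu(r)\sim\frac{\Theta_0\,r^\gamma}{(m-2)2^\gamma\Gamma(1+\gamma/2)}=\frac{\pi bc_*}{(m-2)\gamma}\,r^\gamma.\qedhere
\]
\end{proof}

\subsection{The scale of the core}

\begin{proof}[Proof of Theorem \ref{th2}(a)]
Fix a small $\theta>0$. We describe the rescaled solution at time $-\theta$, as $R\to0$. Constants may depend on $\theta$, except those in the terms written $O(\theta)$. With a small $a>0$, put
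\[
\delta=\ep^a,\qquad r_0=\ep^{a'},\qquad a'=\frac{a(m-2)}8,\qquad\kappa=\frac{a'(m-2)}4 .
\]
Proposition \ref{diss} gives $\int_{-1}^{-\theta}(D+\ep)\,dt\le C\ep^{1-\kappa}$. So for $r_j=r_0\ep^{j\kappa}$, $j\ge0$, we can choose times
\[
t_j\in[-\theta-r_j^2,-\theta]\qquad\text{with}\qquad D(t_j)\le C\ep^{1-\kappa}r_j^{-2}.
\]
By \eqref{move}, if $t,t'\in[-\theta-r_j^2,-\theta]$, then
\begin{equation}\label{move2}
\big|\|\omega\|_{L^2(\rho_i(t))}-\|\omega\|_{L^2(\rho_i(t'))}\big|\le Cr_j\ep^{(1-\kappa)/2}\|\nabla\omega\|_\infty .
\end{equation}

\step{1}{The scale at time $t_0$.}
At $t_0$ we have $D\le C\ep^{1-\kappa-2a'}\le\sqrt\ep$. So $t_0$ is a bubble time, with $\alpha\to\alpha^0$ and $\|\bff-\bU\|_1\to0$.

In $\langle G\rangle(t_0,\delta)$, replace $\br$ by $\bU$ and $\bs$ by $\bs(\alpha)$. By \eqref{b1} and Lemma \ref{outer}, the error is $O(\delta^{m/2-1}(\ep+\sqrt{\ep D}))=o(\ep)$. Next replace $\xi$ by $\bar x$. Since $G$ and $\bU$ are radial, the first order error vanishes. By \eqref{b2}, the remaining error is $O(\delta^{-N}D^{1+2c_0})$, which is $o(\ep)$ if $a$ is small. With $\eta=\lambda/\sqrt\delta\to0$, we obtain
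\[
\langle G\rangle(t_0,\delta)=\delta^{m/2-1}\sum_i\int\big(g_i(|y|^2/4)-g_i(0)\big)\,\eta^{-2}Q_i^\alpha(y/\eta)\,dy+o(\ep).
\]
If $m_i=m$, then \eqref{tail} and dominated convergence show that the integral equals
\[
-(C_mc_i+o(1))\,\eta^{m_i(\alpha)-2}.
\]
If $m_i>m$, the integral is $O(\eta^{q-2})$, which is of lower order.

On the other hand, \eqref{lin1} and Proposition \ref{density} give
\[
\langle G\rangle(t_0,\delta)=-\Theta_0R^\gamma\theta\,(1+O(\theta)+o(1)).
\]
Comparing the two expressions, we first see that $\eta\ge\ep^C$. By \eqref{b4}, we may then replace $m_i(\alpha)$ by $m$ in the exponents. So the scale $\lambda_0$ at time $t_0$ satisfies
\begin{equation}\label{scale}
\lambda_0^{m-2}=b\,\theta R^\gamma\,(1+O(\theta)+o(1)).
\end{equation}
In particular, $\lambda_0^{m-2}$ is comparable to $\ep$.

\step{2}{The scale does not oscillate.}
Let $J$ be the first index with $r_J\le\lambda_0\ep^{-1/4}$. Then $J$ is bounded independently of $R$, and $r_j\ge\lambda_0\ep^{-1/8}$ for $j\le J$. We prove by induction on $j\le J$ that $t_j$ is a bubble time, whose steady state $\bU^j$ has parameters $(\alpha_j,\lambda_j,\bar x_j)$ with
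\begin{equation}\label{ind}
\alpha_j\to\alpha^0,\qquad\|\bff(t_j)-\bU^j\|_1\to0,\qquad|\bs(\alpha_j)-\bs|\le C\ep^c,\qquad\lambda_j/\lambda_0\to1 .
\end{equation}
The case $j=0$ is Step 1. Assume \eqref{ind} for some $j<J$.

Put $r=r_j\ep^{1/10}$, so that $\lambda_j/r\to0$. Apply \eqref{move2} with $\omega=\psi_r(\cdot-\bar x_j)$. It shows that all but $o(1)$ of the mass of $\bff(t_{j+1})$ lies in $B_{2r}(\bar x_j)$. Hence at time $t_{j+1}$,
\[
\I(\bff)\ge c\|\bff\|_2^2\ge cr^{-2},\qquad\text{and so}\qquad D/\I(\bff)\to0 .
\]
Thus $t_{j+1}$ is a bubble time, and the first two claims in \eqref{ind} hold. The concentration of the mass also gives
\begin{equation}\label{near}
\lambda_{j+1}+|\bar x_{j+1}-\bar x_j|\le Cr_j\ep^{1/10}.
\end{equation}

Now let $\omega=\omega_0((\cdot-\bar x_j)/r_j)$, for a fixed $\omega_0\in C_c^1$. At the times $t_j$ and $t_{j+1}$, \eqref{hardy} gives
\[
\big|\|\omega\|_{L^2(f_i)}-\|\omega\|_{L^2(U_i)}\big|\le\|\omega w_i\|_2\le Cr_j\sqrt D .
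\]
Together with \eqref{move2}, this yields
\begin{equation}\label{chain}
\big|\|\omega\|_{L^2(U_i^{j+1})}-\|\omega\|_{L^2(U_i^j)}\big|\le C\ep^{(1-3\kappa)/2}.
\end{equation}
First take $\omega_0=\psi$. By \eqref{near} and \eqref{tail}, we get $|\bs(\alpha_{j+1})-\bs(\alpha_j)|\le C\ep^c$. This is the third claim.

Next take a non-zero $\omega_0$ supported in an annulus, and an index $i$ with $m_i=m$. By \eqref{near} and \eqref{tail}, there is $C_0>0$ such that
\[
\|\omega\|^2_{L^2(U_i^l)}=(C_0+o(1))\,(\lambda_l/r_j)^{m_i(\alpha_l)-2},\qquad l=j,\ j+1 .
\]
For $l=j$, this is at least $c\,\ep\,r_0^{2-m}=c\,\ep^{1-4\kappa}$, which is much larger than $\ep^{1-3\kappa}$. By \eqref{chain}, the ratio of the two quantities tends to $1$. It follows first that $\lambda_{j+1}\ge\ep^C$. Since $|m_i(\alpha_l)-m|\le C\ep^c$, it then follows that $\lambda_{j+1}/\lambda_j\to1$. This completes the induction.

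\step{3}{Conclusion.}
Apply \eqref{move2} between $t_J$ and $-\theta$, with $\omega=\omega_0((\cdot-\bar x_J)/\lambda_0)$. The error is $O(\ep^{1/4-\kappa/2})$. So \eqref{ind} gives
\[
\lambda_0^2\,\br(\bar x_J+\lambda_0y,-\theta)\rightharpoonup\bQ(y)
\]
in the sense of measures.

We return to the original variables. Given $t<T$, take $R^2=(T-t)/\theta$. By \eqref{scale}, the scale $R\lambda_0$ satisfies
\[
(R\lambda_0)^{m-2}=b\,(T-t)\,(1+O(\theta)+o(1)).
\]
Let $\theta\to0$ sufficiently slowly as $t\to T$. We obtain points $x(t)\to0$ such that
\[
\lambda(t)^2\,\br(x(t)+\lambda(t)y,t)\rightharpoonup\bQ(y).
\]
The limit has no atoms, so by Lemma \ref{epsreg} the convergence is locally uniform in $y$.

The core thus accounts for the whole mass $\bs$. Also, $\br(t)\to\br^*$ locally uniformly in $B_{4R_0}\setminus\{0\}$. These two facts give $\|\br(t)-\br^*-\bQ_t\|_{L^1(B_{2R_0})}\to0$.

Finally, let $|x|\le R_0$ and $|x-x(t)|\ge C_1\lambda(t)$, with $C_1$ large. For $t$ near $T$, the disc of radius $|x-x(t)|/2$ centred at $x$ has mass at most $\varepsilon_0$. By Lemma \ref{epsreg},
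\[
\lambda(t)^2|\br(x,t)|\le C\lambda(t)^2|x-x(t)|^{-2}\le CC_1^{-2}.
\]
Since $C_1$ is arbitrary, this and the locally uniform convergence prove the $L^\infty$ statement.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{epsreg}]
By scaling and translation, take $r=1$ and $x_0=0$. If $\tau_0$ is small in terms of $\varepsilon_0$, then \eqref{lip} gives
\[
\int_{B_{1/2}}|\br(t)|\le2\varepsilon_0\qquad\text{for }|t-t_0|\le2\tau_0,\ t<T .
\]
Put $d(x,t)=\min\{\frac12-|x|,\ (t-t_0+2\tau_0)^{1/2}\}$. Fix $t_1<T$ with $|t_1-t_0|\le2\tau_0$. Let $(x',t')$ maximize $d^2|\br|$ on $\overline B_{1/2}\times[t_0-2\tau_0,t_1]$.

Suppose that the maximum exceeds $16$, and put $s=|\br(x',t')|^{-1/2}<d(x',t')/4$. Then $|\br|\le4s^{-2}$ on $B_{2s}(x')\times[t'-s^2,t']$. By \eqref{field}, $|\nabla v_i|\le C/s$ on $B_s(x')\times[t'-s^2,t']$. The local boundedness estimate for linear parabolic equations with bounded drift gives
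\[
s^{-2}=|\br(x',t')|\le Cs^{-4}\int_{t'-s^2}^{t'}\int_{B_s(x')}|\br|\le C\varepsilon_0s^{-2},
\]
with $C=C(A,|\bb|)$. This is impossible for small $\varepsilon_0$. Hence $d^2|\br|\le16$. The bound on $\nabla v_i$ follows from \eqref{field}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
The hypothesis implies that $\nabla\bm Z\to0$ at infinity, so $\bm Z=o(|y|)$. Also, $\bm Z$ is smooth and solves
\[
-\Delta Z_i=\sum_ja_{ij}Q_jZ_j .
\]
Its radial part solves the linearized ODE and is regular at $0$, so it is determined by its value there. It is therefore a combination of the $\partial_{\alpha_k}\ln\bQ^\alpha$.

Let $\bm z(r)$ be the coefficient of $\cos k\vartheta$ or $\sin k\vartheta$ in $\bm Z$, with $k\ge1$. Since $\bm z=o(r)$ and all $m_j>2$,
\[
z_i=\mathcal G_k\Big[\sum_ja_{ij}Q_jz_j\Big],\qquad\mathcal G_k[F](r)=\frac1{2k}\int_0^\infty\Big(\frac{\min\{r,s\}}{\max\{r,s\}}\Big)^kF(s)\,s\,ds .
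\]
The positive functions $\phi_i=-(\ln Q_i)'=O(1/r)$ solve the same system with $k=1$. Multiply the inequality
\[
|z_i|\le\mathcal G_1\Big[\sum_ja_{ij}Q_j|z_j|\Big]
\]
by $Q_i\phi_ir$, integrate, and sum over $i$. By the symmetry of $A$ and of $\mathcal G_1$, both sides give the finite number $\sum_i\int Q_i\phi_i|z_i|\,r\,dr$. So equality holds everywhere.

For $k\ge2$ the kernel of $\mathcal G_k$ is strictly smaller than that of $\mathcal G_1$, so $\bm z=0$. For $k=1$, equality and irreducibility show that either $\bm z=0$, or all the $z_i$ have the same strict sign. Apply this to $\bm z-c\bm\phi$, where $c$ is chosen so that $\sum_i\int Q_i\phi_i(z_i-c\phi_i)\,r\,dr=0$. We get $\bm z=c\bm\phi$, which corresponds to a translation.
\end{proof}

\end{document}
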